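\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\bbc{{\mathbb C}}
\def\bbp{{\mathbb P}}
\def\bbr{{\mathbb R}}
\def\bbz{{\mathbb Z}}
\def\bfv{{\bf v}}
\def\bfp{{\bf p}}
\def\bfq{{\bf q}}
\def\gz{{\mathfrak z}}
\def\ddb{i\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}

\begin{document}

\title[Yau's Compactification Problem]{The Sasaki Cone, Momentum Constructions, and Yau's Compactification Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yau asked for a proof that a complete K\"ahler manifold is Zariski open in a compact K\"ahler manifold if its Ricci curvature is positive, or if it is Ricci-flat and of finite topological type. We show that both statements are false. In every complex dimension $n\geq 3$ we construct a complete Calabi-Yau manifold of bounded curvature, diffeomorphic to $S^2\times\bbr^{2n-2}$, which has no K\"ahler compactification. In every dimension $n\geq 5$ we construct a complete K\"ahler manifold of positive Ricci curvature and finite topological type which has none. The first metrics come from a momentum construction whose circle collapses along a transcendental curve. The second come from moving a Reeb vector field towards the boundary of the Sasaki cone of $S^3$ as the radius grows.
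\end{abstract}

\maketitle

\section{Introduction}
In this paper we use the momentum description of K\"ahler metrics, together with deformations in the Sasaki cone, to construct complete K\"ahler manifolds that cannot be compactified. Call a complex manifold {\it compactifiable} if it is biholomorphic to the complement of a closed analytic subset of a compact K\"ahler manifold. Every quasi-projective manifold is compactifiable. In his 1978 ICM address \cite{Yau80} Yau proposed that complete Ricci-flat K\"ahler manifolds can be compactified. Anderson, Kronheimer and LeBrun \cite{AKL89} then found examples of infinite topological type, and the problem took the following form \cite[Problem 71]{Yau93}, see also \cite{Liu21}: {\it show that a complete K\"ahler manifold is compactifiable if it has positive Ricci curvature, or if it is Ricci-flat and has finite topological type.}

There are affirmative answers when the geometry at infinity is controlled. For positive Ricci curvature they are due to Mok \cite{Mok90}, To \cite{To91} and Liu \cite{Liu21}. In the Ricci-flat case there are compactification theorems for asymptotically cylindrical manifolds \cite{HHN15}, for manifolds with Euclidean volume growth and quadratic curvature decay \cite{Liu21,CoHe24}, and for hyperk\"ahler surfaces with square integrable curvature \cite{SuZh24}. To our knowledge both parts of the general problem have remained open. We answer both in the negative.

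\begin{theorem}\label{flatthm}
For every $n\geq 3$ there is a complete Ricci-flat K\"ahler manifold of complex dimension $n$ which is diffeomorphic to $S^2\times\bbr^{2n-2}$ and is not compactifiable. It has trivial canonical bundle, bounded curvature, and volume growth of order $2n-1$.
\end{theorem}

For $n=3$ the manifold is a small resolution of the hypersurface
$$xy=z_2\,(z_2-\cos\sqrt{z_1}\,)$$
in $\bbc^4$. It contains infinitely many isolated rational curves, all in one homology class. The obstruction is therefore holomorphic, whereas in \cite{AKL89} it is topological. Our examples of positive Ricci curvature also have finite topological type, although the problem does not require this.

\begin{theorem}\label{posthm}
For every $n\geq 5$ there is a complete K\"ahler manifold of complex dimension $n$ with positive Ricci curvature which is not compactifiable. It is diffeomorphic to the product of $\bbr^4$ with a Fano manifold.
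\end{theorem}

The method starts from the work of Boyer and T{\o}nnesen-Friedman \cite{BoTo16}. They attach a weighted $3$-sphere to a regular Sasaki manifold along a circle action, describe metrics by the admissible profile functions $\Theta$ of \cite{ACGT08}, and use the Reeb vector field $\bfv=(v_1,v_2)$ in the two dimensional Sasaki cone as a free parameter. For Theorem \ref{posthm} we make $\bfv$ a function of the radius. Positive Ricci curvature restricts the directions in which $\bfv$ can move, but it allows $v_2\to\infty$ with $v_1=3/2$. The Ricci potential of the resulting metric on $\bbc^2$ grows fast enough to dominate a transcendental function of $z_1$. We attach a Fano manifold along a circle action and use this function to vary its complex structure. Slowly varying cones were used in Riemannian geometry by Perelman \cite{Per97} and by Colding and Naber \cite{CoNa13}.

For Theorem \ref{flatthm} we keep the moment map as a coordinate and let the profile depend on the point of the base as well. This is the generalized Gibbons-Hawking ansatz of Pedersen and Poon \cite{PePo91}. The idea of obtaining approximate Calabi-Yau metrics from its linearization, with Taub-NUT geometry normal to the fixed locus, is taken from Sun and Zhang \cite{SuZh19} and Li \cite{Li23}. The new point is that the fixed locus can be transcendental: the graph of $\cos\sqrt{z_1}$ has bounded geometry, and its area grows slowly enough for a perturbation argument.

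Our results leave open the Ricci-flat case for $n=2$, the positive case for $2\leq n\leq 4$, and both cases under the extra hypothesis of Euclidean volume growth. We do not consider non-K\"ahler compactifications.

In Section \ref{mfdsec} we define the complex manifolds, determine their topology, and show that they are not compactifiable. Section \ref{conesec} treats the deformation in the Sasaki cone, and Section \ref{possec} deduces Theorem \ref{posthm}. Sections \ref{momsec} and \ref{flatsec}, which are independent of the previous two, give the approximate Ricci-flat metrics and the proof of Theorem \ref{flatthm}.

\section{The Manifolds and Their Topology}\label{mfdsec}
Throughout this section $h\not\equiv0$ is an entire function of one variable with infinitely many zeros, and $z=(z_1,z_2)\in\bbc^2$.

\subsection{An Obstruction}
Let $M$ be a complex manifold of finite topological type and let $\alpha\in H_2(M,\bbr)$. Consider the compact effective $1$-cycles of class $\alpha$ that meet no other such cycle. We denote the union of their supports by $I_\alpha\subset M$.

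\begin{lemma}\label{obstr}
If $M$ is compactifiable, then $I_\alpha$ has finitely many connected components.
\end{lemma}

\begin{proof}
Write $M=\bar M\setminus D$ with $(\bar M,\bar\omega)$ compact K\"ahler. The effective $1$-cycles of $\bar M$ with volume $\langle[\bar\omega],\alpha\rangle$ form a compact complex space $\mathcal C$, and $\{(C,x): x\in|C|\}$ is analytic in $\mathcal C\times\bar M$ \cite{Bar75,Fuj78,Lie78}. A subset of a compact complex space is called constructible if it is a finite Boolean combination of closed analytic subsets. Such a set has finitely many connected components, each of them constructible. By the Chevalley-Remmert theorem its image under a holomorphic map of compact spaces is constructible \cite{Loj91}.

The cycles missing $D$ form a Zariski open subset of $\mathcal C$, on which the class in $H_2(M,\bbr)$ is locally constant. So those of class $\alpha$ form a constructible set $\mathcal C_\alpha$. The set of triples $(C,C',x)$ with $C\neq C'$ in $\mathcal C_\alpha$ and $x\in|C|\cap|C'|$ is constructible. Hence so is the set of cycles in $\mathcal C_\alpha$ that occur in no such triple, and so is the union $I_\alpha$ of their supports.
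\end{proof}

\subsection{Affine Line Bundles}\label{Ysec}
Put $f_-=z_2$ and $f_+=z_2-h(z_1)$. Define the threefold $Y_h$ by gluing the two manifolds
$$Y_\pm=\{(z,x_\pm,y_\pm)\in\bbc^4~|~x_\pm y_\pm=f_\pm(z)\}$$
over $\bbc^2$ along the open sets $x_\pm\neq0$, using $x_+x_-=1$. The form
$$\Omega=dz_1\wedge dz_2\wedge dx_-/x_-$$
extends to a holomorphic volume form on $Y_h$. The circle acts with weight $1$ on $x_-,y_+$ and weight $-1$ on $x_+,y_-$.

\begin{proposition}\label{Yprop}
For $k\geq0$ the manifold $Y_h\times\bbc^k$ is diffeomorphic to $S^2\times\bbr^{4+2k}$ and is not compactifiable.
\end{proposition}

\begin{proof}
The functions $(z_1,x_\pm,y_\pm)$ are global coordinates on $Y_\pm$, and $y_+=x_-^2y_--h(z_1)x_-$. Thus $Y_h$ is an affine line bundle over $\bbc\bbp^1\times\bbc$ modeled on $\mathcal O(-2)$. It has a smooth section, so it is diffeomorphic to $T^*S^2\times\bbr^2\cong S^2\times\bbr^4$.

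On a connected compact curve $z$ is constant. The fiber over $z$ contains a compact curve only if $f_+(z)=f_-(z)=0$, and then the curve is $\{y_\pm=0\}$. So there is one compact curve for each zero of $h$. All of them project isomorphically to $\bbc\bbp^1$ and thus have the same class $\alpha$. In $Y_h\times\bbc^k$ the set $I_\alpha$ therefore has one component for each zero of $h$, and Lemma \ref{obstr} applies.
\end{proof}

\subsection{Families of Fano Threefolds}\label{Xsec}
Let $\mathcal F\subset\bbc\bbp^2\times\bbc\bbp^2\times\bbc$ be the hypersurface
\begin{equation}\label{fano}
x_0y_0^2+x_1y_1^2+x_2y_2^2+\lambda x_0y_1y_2=0.
\end{equation}
The coefficients of $x_0,x_1,x_2$ have no common zero. Hence $\lambda:\mathcal F\to\bbc$ is a smooth family of Fano threefolds, with anticanonical bundle $\mathcal O(2,1)$. The group $\bbc^*$ acts on $\mathcal F$ with weights $2,-1,1$ on $x_1,y_1,\lambda$. Let $F$ be the fiber over $0$, and set
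$$X_h=\{(q,z)\in\mathcal F\times\bbc^2~|~\lambda(q)=h(z_1)\}.$$

\begin{proposition}\label{Xprop}
For $k\geq0$ the manifold $X_h\times\bbc\bbp^k$ is diffeomorphic to $F\times\bbc\bbp^k\times\bbr^4$ and is not compactifiable.
\end{proposition}

\begin{proof}
The first statement is Ehresmann's theorem. Let $\alpha$ be the class of a line in one of the conics \eqref{fano} obtained by fixing $x$, $z$ and the point of $\bbc\bbp^k$. Considering degrees, we see that every effective cycle of class $\alpha$ is such a line. By the Lefschetz theorem all such lines have class $\alpha$. A line meets no other exactly when its conic has rank one. This happens for $x=[0:1:0]$ and $x=[0:0:1]$ with $z$ arbitrary, and for $x=[1:0:0]$ with $h(z_1)=0$. So $I_\alpha$ has infinitely many components.
\end{proof}

\section{Deforming in the Sasaki Cone of $S^3$}\label{conesec}
For a torus invariant K\"ahler form $\ddb\varphi$ on $\bbc^2$ we write
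$$s_j=\log|z_j|^2,\qquad \psi=-\log\det(\varphi_{j\bar k}),\qquad p_j=\partial\psi/\partial s_j .$$
The Ricci form is $\rho=\ddb\psi$, and $p=(p_1,p_2)$ is smooth across the axes.

\subsection{Admissible Cones}
For $\bfv=(v_1,v_2)$ with $v_1,v_2>1$ and for $\gz\in[-1,1]$ put
$$\Theta=1-\gz^2+\frac{\ell_1\ell_2}{\ell_1+\ell_2},\qquad \ell_1=2(v_1-1)(1+\gz),\quad \ell_2=2(v_2-1)(1-\gz).$$
The fraction has second derivative $-2(\ell_1'\ell_2-\ell_1\ell_2')^2/(\ell_1+\ell_2)^3<0$. Hence
\begin{equation}\label{Theta}
\Theta(\pm1)=0,\qquad \Theta'(-1)=2v_1,\qquad \Theta'(1)=-2v_2,\qquad \Theta''<-2 .
\end{equation}
The endpoint conditions are those of the admissible Sasaki data in \cite{BoTo16}. They imply that the equations
$$(1+\gz)c_1=\exp\int_0^\gz\frac{v_1(1-\zeta)}{\Theta(\zeta)}d\zeta,\qquad (1-\gz)c_2=\exp\int_0^\gz\frac{-v_2(1+\zeta)}{\Theta(\zeta)}d\zeta$$
define positive functions $c_j(\gz,\bfv)$ that are smooth up to $\gz=\pm1$. If $v_1=v_2$ then $c_1=c_2=1$. We write points of $S^3$ as $w=(w_1,w_2)$ with $|w_1|^2=1+\gz$ and $|w_2|^2=1-\gz$.

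\begin{lemma}\label{cone}
The map $z_j=e^{v_jt/2}\sqrt{c_j}\,w_j$ is a diffeomorphism from $\bbr\times S^3$ to $\bbc^2\setminus\{0\}$, and the following hold:
\begin{enumerate}
\item $\ddb t$ is semipositive with kernel spanned by $\partial_t,J\partial_t$, and $\ddb e^t$ is a K\"ahler cone metric.
\item Its Ricci form is $\rho=(-\Theta''-2)\,\ddb t$.
\item $p_1,p_2\geq0$ and $\bfv\cdot p=v_1+v_2-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Off the axes $ds_1=v_1(dt+(1-\gz)d\gz/\Theta)$ and $ds_2=v_2(dt-(1+\gz)d\gz/\Theta)$, that is,
$$dt=\frac{1+\gz}{2v_1}ds_1+\frac{1-\gz}{2v_2}ds_2,\qquad \frac{d\gz}{\Theta}=\frac{ds_1}{2v_1}-\frac{ds_2}{2v_2}.$$
So the map is a local diffeomorphism there. It is one along the axes as well, since $d\gz$ vanishes on them. It is proper, hence a covering, hence a diffeomorphism.

In the variables $s_j$ the Hessian of $t$ is $d\gz^2/\Theta$ and that of $\log\Theta$ is $\Theta''d\gz^2/\Theta$. On $z_1=0$ we have $t_{1\bar1}=\lim(1+\gz)/(2v_1|z_1|^2)>0$, and similarly on $z_2=0$. This proves (1). The Hessian of $e^t$ has determinant $e^{2t}\Theta/(2v_1v_2)^2$, so up to a constant $\psi=s_1+s_2-2t-\log\Theta$. This gives (2), and also
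$$v_1p_1=v_1-1-\gz-\Theta'/2,\qquad v_2p_2=v_2-1+\gz+\Theta'/2 .$$
By \eqref{Theta} the first expression increases from $0$ and the second decreases to $0$. This proves (3).
\end{proof}

\subsection{Moving the Reeb Vector Field}
For $\tau\geq0$ let $v_2=1+\tau$. Let $v_1(\tau)$ be smooth and nondecreasing, equal to $1+\tau$ for $\tau\leq1/4$ and to $3/2$ for $\tau\geq1$. Put $A=v_1+v_2-2$. Both $A/v_1=1+(v_2-2)/v_1$ and $A/v_2=1+(v_1-2)/v_2$ have positive derivative. For the first this is because $v_1'=0$ where $v_2>2$, and for the second it is because $v_1<2$. So $v_j'<v_jA'/A$ for $\tau>0$. If $P(w,\tau)$ denotes the vector $p$ of the cone $\bfv(\tau)$, then Lemma \ref{cone}(3) gives
\begin{equation}\label{outward}
\bfv\cdot\partial_\tau P=A'-\bfv'\cdot P>0\qquad\text{on }S^3\times(0,\infty).
\end{equation}
This inequality will supply positive Ricci curvature in the radial direction.

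\begin{proposition}\label{base}
There is a complete K\"ahler metric $\omega_B$ on $\bbc^2$ with bounded curvature whose smallest Ricci eigenvalue $\kappa$ is everywhere positive and satisfies
\begin{equation}\label{kappa}
|\Rm|^2+|\nabla\Ric|^2+|\nabla^2\Ric|\leq C\kappa .
\end{equation}
Moreover, for every $N>0$ there is an entire function $h(z_1)\not\equiv0$ with infinitely many zeros which, as a section of the trivial line bundle with Hermitian metric $e^{-\psi/N}$, satisfies $\sum_{j\leq4}|\nabla^jh|\leq\kappa$.
\end{proposition}

\begin{proof}
Let $k$ be a positive smooth function on $[0,\infty)$ equal to $1$ on $[0,1/4]$. For $0<\epsilon<1$ put $u(\tau)=\epsilon(1-e^{-\tau/\epsilon})k(\tau)$ and $\delta=\sum_{j\leq5}|u^{(j)}|$. By taking for $k$ a sum of bump functions with rapidly decreasing coefficients, and then taking $\epsilon$ small, we can make $\delta$ smaller on $[1/4,\infty)$ than any prescribed positive continuous function. We shall impose finitely many conditions of this kind.

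Let $\tau(t)$ be the solution of $\dot\tau=u(\tau)$ which equals $\epsilon\log(1+e^t)$ as long as $\tau\leq1/4$. It increases from $0$ to $\infty$. Define
\begin{equation}\label{drift}
z_j=e^{\alpha_j(t)/2}\sqrt{c_j\bigl(\gz,\bfv(\tau(t))\bigr)}\;w_j,\qquad \alpha_j(t)=t+\int_{-\infty}^t\bigl(v_j(\tau(t'))-1\bigr)dt',
\end{equation}
and set $\omega_B=\ddb e^t$.

{\it The region $\tau\leq1/4$.} Here $|z|^2=2e^{\alpha_1}$, and $\alpha_1-t$ is a smooth function of $e^t$. So $e^t$ is a smooth function of $|z|^2$ with positive derivative at the origin. Put $S=\log|z|^2$ and $v=1+\tau=dS/dt$. A function of $S$ is strictly plurisubharmonic when its first two derivatives are positive. For $e^t$ these derivatives are $e^t/v$ and $e^t(v-\dot\tau)/v^3$. Hence $\omega_B$ is K\"ahler, and up to a constant $\psi=2S-2t+4\log v-\log(v-\dot\tau)$. With $y=e^t/(1+e^t)$ we have $\dot\tau=\epsilon y$ and $3\ddot\tau+\dddot\tau=\epsilon y(1-y)(4-2y)\geq0$. Therefore, for small $\epsilon$,
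$$\frac{d}{dt}\psi_S=\frac{2\dot\tau+3\ddot\tau+\dddot\tau}{v^2}+O(\dot\tau^2)\geq\dot\tau .$$
Since $\psi_S$ vanishes at the origin, and $\dot\tau$ is comparable to $|z|^2$ near it, $\rho$ is positive on this whole ball.

{\it The region $\tau\geq1/4$.} In this step constants, including those implied by $O$, are positive continuous functions of $\tau$ independent of $k$ and $\epsilon$. We have $\dot\tau\leq\delta$ and $\tau^{(j)}=O(\delta\dot\tau)$ for $2\leq j\leq6$.

After its $j$th component is multiplied by $e^{-\alpha_j/2}$, the differential of \eqref{drift} is a smooth function of $(w,\tau,\dot\tau)$. At $\dot\tau=0$ it is the one for the cone $\bfv(\tau)$. Also $\partial_t\log|z_j|^2=v_j+O(\dot\tau)\geq1$ for small $\delta$. So \eqref{drift} is a proper local diffeomorphism, hence a diffeomorphism onto $\bbc^2\setminus\{0\}$. We pull everything back to the cylinder $\bbr\times S^3$, with its product metric $\bar g$. Then
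\begin{equation}\label{list}
J,\qquad e^{-t}\omega_B,\qquad \psi-(\alpha_1+\alpha_2-2t),\qquad p,\qquad \rho
\end{equation}
are fixed smooth functions of $w,\tau,\dot\tau,\dots,\tau^{(4)}$. They reduce to the corresponding quantities for the cone when the derivatives of $\tau$ are set to zero. In particular, for small $\delta$ the form $\omega_B$ is positive and $de^{t/2}$ has bounded length. So $\omega_B$ is complete.

Fix a point, let $\tau_0$ be the value of $\tau$ there, and let $\xi=\sum v_j(\tau_0)\partial/\partial s_j$. This is a real holomorphic vector field with $J\xi$ tangent to the torus orbits. Hence $\rho(\xi,J\xi)$ is a fixed positive multiple of $\xi\xi\psi=\xi(\bfv(\tau_0)\cdot p)$. At our point $\xi=\partial_t+O(\dot\tau)$. The derivatives of $\bfv(\tau_0)\cdot p$ along $S^3$ are $O(\dot\tau)$ there, because $\bfv(\tau_0)\cdot P(w,\tau_0)$ is constant in $w$. Finally $\partial_tp=\dot\tau\,\partial_\tau P+O(\delta\dot\tau)$. By \eqref{outward},
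$$\xi\xi\psi=\dot\tau\,\bfv\cdot\partial_\tau P+O(\delta\dot\tau)\geq c\dot\tau .$$
Complete $\xi$ to a complex basis by a unit vector in the contact plane of the cone. By Lemma \ref{cone}(2), the Hermitian matrix of $\rho$ in this basis has diagonal entries at least $c\dot\tau$ and $c$, and off-diagonal entries $O(\dot\tau)$. Hence $\Ric\geq c\,\dot\tau\,\bar g$ for small $\delta$.

{\it Behavior as $t\to\infty$.} Let $C(\tau)$ be a smooth function which bounds $1/c$, the inverse of $e^{-t}\omega_B$, and the $C^4(\bar g)$ norms of $e^{-\alpha_1/2}z_1$ and of the first three quantities in \eqref{list}. We require in addition that $(1+|C'|)\delta\to0$ as $\tau\to\infty$. Then $C(\tau(t))=o(t)$. Also $\log\dot\tau=o(t)$, since its derivative is $u'(\tau)$. It follows that
$$\kappa\geq e^{-t-o(t)},\qquad |\nabla^j\Rm|\leq e^{-(1+j/2)t+o(t)}\quad(j\leq2).$$
This gives \eqref{kappa} and the boundedness of the curvature.

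Since $\alpha_1+\alpha_2-2t$ has derivative $A\to\infty$, the minimum $\Psi(t)$ of $\psi$ over $\{t\}\times S^3$ satisfies $\Psi(t)/t\to\infty$. Since $v_1\leq3/2$, the function $z_1$ and its first four derivatives are $O(e^t)$. So are the first four derivatives of $\psi$. Now $e^{\Psi/4N}$ grows faster than every power of $e^t$. Hence, if $\zeta_i\to\infty$ fast enough, the product $h=\prod_i(1-z_1/\zeta_i)$ satisfies
$$\max_{|z_1|\leq e^{2t}}|h|=O(e^{\Psi(t)/4N}).$$
By Cauchy's estimates the norm of $\nabla^jh$, $j\leq4$, in the metric $e^{-\psi/N}$ is at most $e^{O(t)-\Psi(t)/4N}=o(\kappa)$. It remains to multiply $h$ by a small constant.
\end{proof}

\begin{remark}
On the $z_1$-axis $P_1=A/v_1$ tends to infinity. So the Ricci form has infinite integral over this line. This is what makes room for the zeros of $h$.
\end{remark}

\section{Positive Ricci Curvature}\label{possec}
We now prove Theorem \ref{posthm}. By Yau's theorem \cite{Yau78} the Fano manifold $F$ of Section \ref{Xsec} has an $S^1$-invariant K\"ahler form $\omega_F\in2\pi c_1(F)$ with Ricci form $\rho_F>0$. It is the curvature of an invariant Hermitian metric on $K_F^{-1}$. Extend this to a smooth $S^1$-invariant metric $|\cdot|$ on the $\bbc^*$-equivariant line bundle $K^{-1}_{\mathcal F/\bbc}$.

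Let $\omega_B$ be as in Proposition \ref{base} and put $\Lambda=\psi/N$. For any entire function $h$, give the pullback of $K^{-1}_{\mathcal F/\bbc}$ to $X_h$ the Hermitian metric $\ell\mapsto|e^{-\Lambda(z)/2}\cdot\ell|$, where the dot denotes the action of $\bbc^*$. Let $\omega_\Lambda$ be its curvature form, and set
$$\omega_h=\omega_B+\omega_\Lambda .$$

To compute over a point $z^0\in\bbc^2$ we use holomorphic coordinates there which are normal for $\omega_B$ to high order. Write $\Lambda=\Lambda_0+G+\bar G$, where $G$ is holomorphic and $\Lambda_0$ has no purely holomorphic or antiholomorphic Taylor terms of order at most four. By $S^1$-invariance, the biholomorphism $(q,z)\mapsto(e^{-G(z)}\cdot q,z)$ replaces the data $(\Lambda,h)$ by $(\Lambda_0,h_0)$ with $h_0=e^{-G}h$. At $z^0$ the $4$-jet of $\Lambda_0$ is $O(1/N)$, and the $4$-jet of $h_0$ is bounded by a multiple of $\sum_{j\leq4}|\nabla^jh|$. Here and below the constants are independent of $z^0$ and of $N\geq1$.

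\begin{lemma}\label{hzero}
Let $h=0$, so that $X_h=F\times\bbc^2$. For large $N$ and every $z^0$, after the normalization above we have
$$\tfrac12(\omega_F+\omega_B)\leq\omega_0\leq2(\omega_F+\omega_B),\qquad \rho(\omega_0)\geq c\,(\omega_F+\kappa\,\omega_B)$$
along the fiber over $z^0$.
\end{lemma}

\begin{proof}
Since $\Lambda_0$ and $d\Lambda_0$ vanish at $z^0$, along this fiber $\omega_\Lambda=\omega_F+m\rho/N$. Here $m$ is a fixed smooth function on $F$, a moment map of the circle action, and $\rho$ is the Ricci form of $\omega_B$. This gives the first statement.

As $z^0$ is arbitrary, the volume form of $\omega_0$ is everywhere the product of the fiber volume form, the volume form of $\omega_B$, and the function
$$D(q,z)=\det\nolimits_\bbc\bigl(1+m(e^{-\Lambda(z)/2}\cdot q)\Ric(z)/N\bigr).$$
The fiber volume forms arise from the invariant metric $\omega_F^3$ on $K_F^{-1}$ by the same twisting as before. Their curvature along our fiber is therefore $\rho_F+\tilde m\rho/N$ for another fixed function $\tilde m$ on $F$. Thus
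$$\rho(\omega_0)=\rho_F+(1+\tilde m/N)\rho-\ddb\log D .$$
By \eqref{kappa} the vertical, mixed and horizontal blocks of the last term are $O(1/N)$, $O(\sqrt\kappa/N)$ and $O(\kappa/N)$. Since $\rho\geq\kappa\,\omega_B$, the lemma follows.
\end{proof}

Fix such an $N$, take $h$ from Proposition \ref{base}, and replace it by $\epsilon h$. Cover $F$ by finitely many holomorphic charts $(u,\lambda)$ of $\mathcal F$. For small $\epsilon$, after our normalization, $X_h$ is given near the fiber over $z^0$ by the graphs $\lambda=h_0(z)$. In the coordinates $(u,z)$,
$$\omega_h=\omega_B+\ddb\,U\bigl(u,h_0(z),\Lambda_0(z)\bigr),$$
where $U$ is a fixed smooth function for each chart. The $4$-jet of $h_0$ at $z^0$ is $O(\epsilon\kappa)$, and all other jets involved are bounded. So along the fiber the coefficients of $\omega_h$ and of its Ricci form differ by $O(\epsilon\kappa)$ from those in Lemma \ref{hzero}.

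Since $\kappa$ is bounded, a single small $\epsilon$ makes $\omega_h$ a K\"ahler form with positive Ricci curvature and $\omega_h\geq\frac14\omega_B$ on all of $X_h$. It is complete because $X_h\to\bbc^2$ is proper. Now take the product with the Fubini-Study metric on $\bbc\bbp^{n-5}$ and apply Proposition \ref{Xprop}. Theorem \ref{posthm} follows.\hfill$\Box$

\section{The Momentum Construction}\label{momsec}
From now on $h(z_1)=R\cos\sqrt{z_1/R}$, where $R$ is a large parameter, and $Y=Y_h$. Rescaling $z$ and $y_\pm$ shows that the complex manifold $Y$ does not depend on $R$. Constants $c,C$ are independent of $R$.

\subsection{The Ansatz}
Let $\Phi(z,\mu)$ be a smooth function on an open subset of $\bbr^5=\bbc^2\times\bbr$. Put $H=(\Phi_{j\bar k})$ and $W=-\Phi_{\mu\mu}$, and suppose $W>0$. The equation $\log|w|^2=-\Phi_\mu$ defines $\mu$ locally as a function of $(z,w)\in\bbc^2\times\bbc^*$. Differentiating it gives
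$$W\partial\mu=\frac{dw}{w}+\sum_j\Phi_{\mu j}\,dz_j=:\tfrac12W\,d\mu+i\theta ,$$
where $\theta$ is a real connection form. The Legendre transform $\varphi=\Phi-\mu\Phi_\mu$ satisfies $\bar\partial\varphi=\sum\Phi_{\bar k}d\bar z_k+\mu\,d\bar w/\bar w$. Hence $\omega=\ddb\varphi$ and the associated symmetric tensor are
\begin{equation}\label{ansatz}
\omega=i\sum H_{j\bar k}dz_j\wedge d\bar z_k+d\mu\wedge\theta,\qquad g=2\sum H_{j\bar k}dz_jd\bar z_k+\frac W2d\mu^2+\frac2W\theta^2 .
\end{equation}
This is a K\"ahler metric where $H>0$. The admissible metrics are of this form with profile $\Theta=2/W$ depending only on $\mu$.

The components of $d\theta$ are linear in the first derivatives of $H$ and $W$. Nothing in \eqref{ansatz} changes if we add a pluriharmonic function of $z$ to $\Phi$. Nor does it change if we replace $(w,\Phi)$ by $(fw,\Phi-\mu\log|f|^2)$ with $f(z)$ holomorphic and nonvanishing.

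Define $E$ by $e^E=4\det H/W$. Then $\omega^3$ is a constant multiple of $e^E\,\Omega\wedge\bar\Omega$, where $\Omega=dz_1\wedge dz_2\wedge dw/w$. So the Ricci form is $-\ddb E$. For a function $b(z,\mu)$ we have $|\partial b|^2=\sum H^{j\bar k}b_jb_{\bar k}+b_\mu^2/W$, and the volume density in $(z,\mu)$ is proportional to $\det H$. The cofactor matrix of $H$ is divergence free. Therefore $\Delta_\omega={\rm tr}_\omega\,\ddb$ is given by
\begin{equation}\label{lap}
4\det H\;\Delta_\omega b=\partial_\mu(e^Eb_\mu)+4\det H\sum H^{j\bar k}b_{j\bar k}.
\end{equation}

\subsection{The Fixed Curves}
With $f_\pm$ as in Section \ref{Ysec} put
$$Z=\bigl(\{f_-=0\}\times\{-R\}\bigr)\cup\bigl(\{f_+=0\}\times\{R\}\bigr)\subset\bbr^5 .$$
Let $d$ be the Euclidean distance to $Z$ and let $\sigma=1+d$.

\begin{lemma}\label{curves}
Let $R\geq1$, and let $B_t\subset\bbr^5$ be any ball of radius $t\geq1$.
\begin{enumerate}
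\item ${\rm Area}(Z\cap B_t)\leq Ct^{5/2}$.
\item $\int_{B_t}\sigma^{-a}\leq C_a\,t^{5-5a/6}$ for $0<a<3$.
\item Let $f$ be $f_+$ or $f_-$. Along any sequence with $R\to\infty$ and $f(z^0)=0$, the functions $f(z^0+\cdot)/|\partial f(z^0)|$ subconverge locally uniformly to a linear form $\eta$ of norm one.
\end{enumerate}
\end{lemma}

\begin{proof}
The area of a holomorphic curve in $\bbc^2$ is the sum of the areas of its two projections, counted with multiplicity. Both curves are graphs over $z_1$. The solutions of $h(z_1)={\rm const}$ have the form $R(\zeta+2\pi k)^2$ with $k\in\bbz$. Their real parts are $R({\rm Re}\,\zeta+2\pi k)^2-R({\rm Im}\,\zeta)^2$, so at most $C\sqrt t$ of them lie in a disc of radius $t$.This gives (1).

For $1\leq s\leq t$, a ball of radius $s$ centered on $Z$ contains area at least $\pi s^2$, by Lelong's inequality. By (1), the set $\{d\leq s\}\cap B_t$ is therefore covered by $Ct^{5/2}s^{-2}$ balls of radius $3s$, and has volume at most $Ct^{5/2}s^3$. To get (2), sum this over dyadic $s\leq t^{5/6}$, and bound the volume of the rest of $B_t$ by $Ct^5$.

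For (3) consider $h_1(\zeta)=\cos\sqrt\zeta$. It satisfies $4\zeta h_1''+2h_1'+h_1=0$ and $h_1^2+4\zeta(h_1')^2=1$. Hence $|h_1''|\leq C(1+|h_1'|)$. By Gronwall's inequality, $|h_1''|\leq C(1+|h_1'(\zeta)|)$ on the whole unit disc about $\zeta$. After rescaling, the functions in (3) have second derivatives $O(1/R)$ on the ball of radius $R$.
\end{proof}

\subsection{The Linearized Solution}
Let $\Gamma(\bfp)=1/(8\pi^2|\bfp|^3)$ be the fundamental solution of $-\Delta$ on $\bbr^5$. For $\bfp=(z,\mu)$ define
$$\Psi_\pm(\bfp)=\int_{\bbc^2}\bigl[\Gamma\bigl(\bfp-(\zeta,\pm R)\bigr)-L^\pm_\zeta(\bfp)\bigr]\log|f_\pm(\zeta)|^2\,d\zeta ,$$
where $L^\pm_\zeta$ is the first order Taylor polynomial at $\bfp=0$ of the term preceding it. For fixed $R$, the subharmonic function $\log|f_\pm|$ is bounded above by $O(1+|\zeta|^{1/2})$. So its $L^1$ norm on $\{|\zeta|\leq t\}$ is $O(t^{9/2})$. The bracket is $O(|\zeta|^{-5})$, and hence the integral converges. Set
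$$\Phi=|z|^2-2\mu^2+\sum_\pm\Bigl(\Psi_\pm+\max(\pm\mu-R,0)\log|f_\pm|^2\Bigr).$$

Where $f_\pm\neq0$, the distributional Laplacians of the two terms in each summand cancel. So the sum is harmonic off the sets $\{f_\pm=0,\ \pm\mu\geq R\}$. There we apply the ansatz with $w=x_-$. Near the points of these sets that are not in $Z$, the function $\Phi-(\pm\mu-R)\log|f_\pm|^2$ is smooth. We use it instead, with $w=f_+x_-=y_+$ for the upper sign and $w=x_-/f_-=1/y_-$ for the lower sign. Thus $H$ and $W$ are smooth on $\bbr^5\setminus Z$.

To compute $H$ we integrate by parts twice, with an error $O(t^{-1/2})$ from a cutoff at radius $t$, and use the Poincar\'e-Lelong formula. Harmonicity then determines $W$. The result is
\begin{equation}\label{gamma}
H=1+\gamma,\qquad W=4(1+{\rm tr}\,\gamma),\qquad \gamma_{j\bar k}(\bfp)=\pi\int_Z\Gamma(\bfp-\bfq)\,\nu_j\bar\nu_k\,dA(\bfq),
\end{equation}
where $\nu=\partial f_\pm/|\partial f_\pm|$. In particular $\gamma\geq0$.

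Let $d\geq1$. Lemma \ref{curves}(1) gives $|D^k\gamma|\leq C_kd^{-1/2-k}$. The measure $|\nu_2|^2dA$ on each component of $Z$ is the pullback of the area of the $z_1$-plane, so $|D^k\gamma_{2\bar2}|\leq C_kd^{-1-k}$. The Cauchy-Schwarz inequality, applied to the integrals, then gives $|D^k\gamma_{1\bar2}|\leq C_kd^{-3/4-k}$. Since $e^E=1+\det\gamma/(1+{\rm tr}\,\gamma)$, we obtain
\begin{equation}\label{far}
|D^k\gamma|\leq C_kd^{-1/2-k},\qquad |D^kE|\leq C_kd^{-3/2-k}\qquad(d\geq1).
\end{equation}

\subsection{The Boundary Conditions}
We next modify $\Phi$ near $Z$ so that the circle collapses smoothly. We describe this for the lower component, writing $f,x,y$ for $f_-,x_-,y_-$ and $m=\mu+R$. Only Lemma \ref{curves} is used about $f$, so the upper component is treated in the same way after $(\mu,w)\mapsto(-\mu,1/w)$.

All limits below are taken along a sequence as in Lemma \ref{curves}(3), with $z^0$ translated to the origin. Since the sequence is arbitrary, the resulting estimates hold uniformly along $Z$ as $R\to\infty$. Put
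$$r=\sqrt{m^2+|f|^2/|\partial f|^2},\qquad \Phi^0=|z|^2-2m^2+r-m\log(r+m).$$
Both $r$ and $d$ converge to $r_\infty=(m^2+|\eta|^2)^{1/2}$. Since $(r+m)(r-m)=|f|^2/|\partial f|^2$, the functions $\Phi^0$ and $\Phi$ have the same singular term $-m\log|f|^2$ for $m<0$. So $\Xi=\Phi-\Phi^0$ is smooth on $\{m<2R\}\setminus Z$.

By Lemma \ref{curves}(1), the part of $Z$ at distance at least $t$ contributes $O(t^{-1/2})$ to \eqref{gamma}. Hence $\gamma$ converges to the integral for the plane $r_\infty=0$, which is $\eta_j\bar\eta_k/(4r_\infty)$. The Hessian of $\Phi^0$ gives the same limits for $H$ and $W$. Thus $\Xi_{j\bar k}$ and $\Xi_{mm}$ tend to zero smoothly on compact subsets of $\{r_\infty>0\}$.

Let $A(z)+mB(z)$ be the first order Taylor polynomial of $\Xi$ in $m$ at $m=3$. Put $\Xi_1=\Xi-A-mB$. Then $\ddb A$ and $\ddb B$ tend to zero smoothly. Integrating $\Xi_{mm}$ twice shows that $\Xi_1\to0$ locally uniformly on $\{\eta\neq0\}$. The maximum principle on discs transverse to $\eta=0$ extends this to $\{m\neq0\}$. Since $\Delta\Xi_1\to0$ smoothly, we conclude that $\Xi_1\to0$ smoothly on compact subsets of $\{r_\infty>0\}$.

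Fix a smooth function $0\leq\chi\leq1$ which is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. In the tube $d<3$ {\it we replace $\Phi$ by $\Phi-\chi(r)\Xi_1$.} For $r\leq1$ the new function is $\Phi^0+A+mB$, with $W=4+1/r$. For $r\geq1$ the quantities $H$ and $W$ change by $o(1)$. So $W\geq3$ everywhere for large $R$.

\begin{proposition}\label{approx}
For large $R$ the modified function defines a complete $S^1$-invariant K\"ahler metric $\omega$ on $Y$. The map $\Pi=(z,\mu):Y\to\bbr^5$ is smooth and proper, and its fibers are the orbits. As $R\to\infty$, with base points at which $d$ is bounded, the metrics subconverge smoothly, together with $J$, $\Pi$ and $r$, to the product of $\bbc$ with a Taub-NUT space. Along such a sequence $E\to0$ smoothly.
\end{proposition}

\begin{proof}
Fix $z$. The set $Z$ cuts the line $\{z\}\times\bbr$ into one, two or three intervals, which correspond to the free $\bbc^*$-orbits in the fiber of $Y$ over $z$. We have $W\geq3$, and $W=4+1/|m|$ near a cut point. So $\log|w|^2$ maps each interval increasingly onto $\bbr$. This identifies the complement of the fixed set in $Y$ with a circle bundle over $\bbr^5\setminus Z$.

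Where $r\leq1$ we have $|x|^2=(r+m)e^{4m-B}$, and therefore $|y|^2=|\partial f|^2(r-m)e^{B-4m}$. In terms of the smooth functions $u_1=|x|^2e^B$ and $u_2=|y|^2e^{-B}/|\partial f|^2$ on $Y$ this reads
\begin{equation}\label{TN}
2m=u_1e^{-4m}-u_2e^{4m},\qquad 2r=u_1e^{-4m}+u_2e^{4m}.
\end{equation}
By the implicit function theorem $m$ and $r$ are smooth across the fixed curve $x=y=0$. The Legendre transform in $m$ gives
$$\omega=\ddb\bigl(|z|^2+A+2m^2+r\bigr),$$
so $\omega$ is smooth as well, and $\Pi$ is smooth and proper.

On a fixed ball about $z^0$ write $B=G+\bar G+o(1)$ with $G$ holomorphic. Put $\tilde x=xe^G$ and $\tilde y=ye^{-G}/|\partial f(z^0)|$, and complete $\eta$ to unitary linear coordinates $(\zeta,\eta)$. Since $\tilde x\tilde y=f/|\partial f(z^0)|$, the functions $(\zeta,\tilde x,\tilde y)$ are holomorphic coordinates on $Y$. In them $\omega$ converges smoothly to
$$\ddb\bigl(|\zeta|^2+|\tilde x\tilde y|^2+2m^2+r\bigr),$$
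where $m$ and $r$ are now given by \eqref{TN} with $u_1=|\tilde x|^2$ and $u_2=|\tilde y|^2$. This is the product of $\bbc$ with the Taub-NUT metric, in the form found by LeBrun \cite{LeB91}. It has $H={\rm diag}(1,1+1/(4r))$ and $W=4+1/r$, hence $E=0$. Convergence where $r\geq1$ follows from that of $H$ and $W$.

It follows that $\omega$ is positive for large $R$, and that $g\geq c\,(|dz|^2+d\mu^2)$. Since $\Pi$ is proper, $g$ is complete.
\end{proof}

\section{The Ricci-Flat Metrics}\label{flatsec}
We first fix the norms. Near a point of $Y$ with $d\leq4$ we use charts of a fixed size provided by Proposition \ref{approx}. Near a point with $d\geq4$ we pass to the universal cover of the preimage of the Euclidean ball of radius $d/4$. We use the radial gauge for $\theta$ and rescale the coordinates by $d$. By \eqref{far}, $J$ and $\sigma^{-2}g$ have uniformly bounded derivatives in these charts, and $\sigma^{-2}g$ is uniformly positive. So for invariant functions the Schauder estimates hold uniformly at scale $\sigma$. For $d\geq4$ the orbits have length between two positive constants, so $Y$ has bounded geometry.

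For an invariant tensor $T$ let $\|T\|_\beta$ be the supremum of $\sigma^\beta$ times its local $C^{1,1/2}$ norm. In this norm lengths are measured with $g$, and each derivative is weighted by $\sigma$. Fix a number $a$ with
$$12/5<a<5/2 .$$
Since $a-1<3/2$, the estimate \eqref{far} and Proposition \ref{approx} give
\begin{equation}\label{small}
\epsilon_R:=\sum_{k\leq2}\sup\,\sigma^{a-1+k}|\nabla^kE|\longrightarrow0\qquad\text{as }R\to\infty .
\end{equation}
In particular $\|E\|_{a-1}\leq C\epsilon_R$ and $|\Ric|\leq C\epsilon_R\,\sigma^{-a}$.

\subsection{A Barrier}
The inequality $a>12/5$ is used in the following lemma.

\begin{lemma}\label{barrier}
For large $R$ there is a smooth function $b$ on $Y$ with $0<b\leq C$ and $\Delta_\omega b\leq-\sigma^{-a}$.
\end{lemma}

\begin{proof}
Choose $q$ with $5-5a/6<q<3$, and let $K=(1+|\bfp|^2)^{-q/2}$ on $\bbr^5$. Then
$$-\Delta K=q\,(1+|\bfp|^2)^{-q/2-2}\bigl(5+(3-q)|\bfp|^2\bigr)\geq c\,|D^2K| .$$
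By Lemma \ref{curves}(2), the convolution $b_0=K*\sigma^{-a}$ is bounded together with its derivatives. It satisfies $-\Delta b_0\geq c\,(\sigma^{-a}+|D^2b_0|)$. For $d\geq3$, formulas \eqref{lap} and \eqref{far} give
$$4\det H\;\Delta_\omega b_0=\Delta b_0+O(d^{-1/2}|D^2b_0|)+O(d^{-5/2}).$$
As $a<5/2$, there are constants $d_0,c_0>0$ such that $\Delta_\omega b_0\leq-c_0\sigma^{-a}$ for $d\geq d_0$. By Proposition \ref{approx} we have $\Delta_\omega b_0\leq C$ for $d\leq d_0$.

To correct the sign there, take $d_1>2d_0$. Put $b_1=\chi(r/d_1)(1+r)^{-1/2}$ on the two tubes $d<3d_1$, and extend it by zero. On the limit space of Proposition \ref{approx}, formula \eqref{lap} gives
$$\Delta_\omega(1+r)^{-1/2}=-(1+r)^{-5/2}\,\frac{1+r/4}{1+4r}\leq-\frac1{16}(1+r)^{-5/2}.$$
Hence, once $R$ is large in terms of $d_1$, we have $\Delta_\omega b_1\leq-c\sigma^{-5/2}$ for $r\leq d_1$, and $\Delta_\omega b_1\leq Cd_1^{-5/2}$ for $d_1\leq r\leq2d_1$. These constants are independent of $d_1$.

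Choose $C_1$ so that $\Delta_\omega(b_0+C_1b_1)\leq-1$ for $d\leq d_0$. Then choose $d_1$ so large that $C_1Cd_1^{-5/2}\leq\frac12c_0(3d_1)^{-a}$. A fixed multiple of $b_0+C_1b_1$ has the required properties.
\end{proof}

\subsection{The Linear Estimate}
The error $E$ decays too slowly for us to bound the K\"ahler potential. We bound its gradient instead.

\begin{proposition}\label{linear}
For large $R$ there is a linear map $T$, from compactly supported invariant $C^{1,1/2}$ functions on $Y$ to closed invariant real $(1,1)$-forms, such that
$${\rm tr}_\omega Tu=u,\qquad \|Tu\|_1\leq C\|u\|_{a-1}.$$
\end{proposition}

\begin{proof}
Solve $\Delta_\omega\varphi_j=u$ with zero boundary values on an exhaustion of $Y$ by smooth invariant domains. By the maximum principle, $|\varphi_j|$ is at most a multiple of $b$ independent of $j$. So the integrals $\int|\partial\varphi_j|^2=-\int u\varphi_j$ are bounded. The Dirichlet Green operators increase with the domain. Hence $\varphi_j$ converges to an invariant solution $\varphi$ of finite energy that depends linearly on $u$. This solution is harmonic outside a compact set. Since $Y$ has bounded geometry, $|\nabla\varphi|\to0$ at infinity.

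Let $M=\sup|\nabla\varphi|<\infty$. Where $\nabla\varphi\neq0$, Bochner's formula gives
$$\Delta_\omega|\nabla\varphi|\geq-|\nabla u|-|\Ric||\nabla\varphi|\geq-C\bigl(\|u\|_{a-1}+\epsilon_RM\bigr)\sigma^{-a}.$$
If $L>C(\|u\|_{a-1}+\epsilon_RM)$, then $|\nabla\varphi|-Lb$ is strictly subharmonic there. A positive supremum of this function would be attained at such a point, which is impossible. Therefore $M\leq C(\|u\|_{a-1}+\epsilon_RM)$. By \eqref{small}, $M\leq C\|u\|_{a-1}$ for large $R$.

On each of our charts the oscillation of $\varphi$ is at most $CM\sigma$. By the Schauder estimate, the local norm of $Tu=\ddb\varphi$ is at most $C(\sigma^{-1}+\sigma^{1-a})\|u\|_{a-1}$. Since $a>2$, this proves the proposition.
\end{proof}

\subsection{The Einstein Condition}
For a real $(1,1)$-form $\beta$ put
$$Q(\beta)=(3\omega\wedge\beta^2+\beta^3)/\omega^3 .$$
The equation $(\omega+\beta)^3=e^{-E}\omega^3$ reads ${\rm tr}_\omega\beta=e^{-E}-1-Q(\beta)$. Since $a-1<2$, for $\|\beta\|_1,\|\beta'\|_1\leq1$ we have
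$$\|Q(\beta)-Q(\beta')\|_{a-1}\leq C\bigl(\|\beta\|_1+\|\beta'\|_1\bigr)\|\beta-\beta'\|_1 .$$

For $j\geq R$ let $\chi_j=\chi(|\Pi|/j)$. On its support $\sigma\leq Cj$, so $\|\chi_j\|_0\leq C$. Consider the map
$$u\longmapsto\chi_j\bigl(e^{-E}-1-Q(Tu)\bigr)$$
on the Banach space of invariant $C^{1,1/2}$ functions supported in ${\rm supp}\,\chi_j$, with the norm $\|\cdot\|_{a-1}$. By \eqref{small} and Proposition \ref{linear}, we can fix $R$ so large that for every $j$ this map is a contraction of a ball of radius $C\epsilon_R$. Its fixed point $u_j$ satisfies $\|Tu_j\|_1\leq C\epsilon_R\leq1/2$.

A subsequence of the forms $Tu_j$ converges in $C^1_{\rm loc}$ to a closed real $(1,1)$-form $\beta$ with
$$(\omega+\beta)^3=e^{-E}\omega^3={\rm const}\cdot\Omega\wedge\bar\Omega,\qquad \|\beta\|_1\leq1/2 .$$
By elliptic regularity for local potentials, $\beta$ is smooth with bounded derivatives. Thus $\omega+\beta$ is a Ricci-flat K\"ahler metric on $Y$ with bounded curvature. It is uniformly equivalent to $\omega$, and hence complete.

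The map $\Pi$ is Lipschitz. The preimages of unit balls of $\bbr^5$ have bounded diameter, and their volumes lie between two positive constants. So the volume growth has order $5$. Taking the product with flat $\bbc^{n-3}$ and applying Proposition \ref{Yprop}, we obtain Theorem \ref{flatthm}.\hfill$\Box$

\end{document}
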